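\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\F}{\mathbb F}
\newcommand{\PC}{\mathbb P_c(\F)}
\newcommand{\PM}[1]{\mathbb P_{\mathrm{Mat}_{#1}}(\F)}
\newcommand{\Mat}[1]{\mathrm{Mat}_{#1}(\F)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Lines}{Lines}

\title{Superlinear Lower Bounds for Arithmetic Proofs\\
and for Proofs of Matrix Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li and Tzameret defined a hierarchy of proof systems whose $d$th level proves
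the identities of $d\times d$ matrices. Its first level is the full system of
arithmetic proofs, an algebraic counterpart of Extended Frege. For $d>2$ they
proved a non-explicit lower bound of $\Omega(n^{2d})$ lines, where $n$ is the
number of variables.

We prove explicit lower bounds, superlinear in the \emph{size} of the identity,
at the two levels that they left out. Over every field, an arithmetic proof that
$n\times n$ matrix multiplication is associative needs $n^4/16$ lines. With fast
matrix multiplication this gives identities of size $s$ that need
$s^{16/9-\varepsilon}$ lines. To our knowledge it is the first superlinear bound
on the number of lines in unrestricted arithmetic proofs. For $d=2$ we give
identities of size $s$ that need $\Omega(s^3)$ lines.

We also sharpen the bound in terms of the number of variables, for all $d\ge2$.
The hardest identities of degree $D$ need $\Theta(n^{D-\ell})$ lines, where
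$\ell=1$ for $D=2d+1$ and $\ell=\Theta(D/d)$ for large $D$. For $2\le d\le5$ we
determine $\ell$ up to an additive constant.
\end{abstract}

\section{Background}

An arithmetic proof derives an equation between two arithmetic circuits from the
axioms of a commutative ring. This system, denoted $\PC$, is due to Hrube\v s
and Tzameret \cite{HT09,HT15}. Over $GF(2)$ it is a fragment of Extended Frege,
and for both systems the known lower bounds on the number of lines have been
linear in the size of the statement proved. Li and Tzameret \cite{LT13} record as
open the problem of proving any superlinear bound for $\PC$, over any field and
even for non-explicit identities.

Hrube\v s \cite{Hru11} proposed to attack this problem by counting applications
of the commutative law. He showed that some identities in $n$ variables need
$\Omega(n^2)$ of them. Li and Tzameret \cite{LT13,LT18} replaced the commutative
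law by a finite basis of the identities of the matrix algebra $\Mat d$, which
gives weaker systems $\PM d$. Their main theorem says that in characteristic
$0$, for $d>2$, some identity of degree $2d+1$ in $n$ variables needs
$\Omega(n^{2d})$ lines in $\PM d$.

That theorem excludes the two strongest systems, $d=1$ and $d=2$. Its hard
identities come from a counting argument and are not known to have small
circuits. It also comes with no upper bound. This paper addresses all three
points.

\section{Overview of our results}

\subsection{The proof systems}

Circuits have binary sum and product gates, and their leaves are variables or
field elements. A line of a $\PC$-proof is an equation between circuits. The
rules are symmetry, transitivity, and the addition or multiplication of two
equations. The axioms are:
\begin{itemize}
\item the commutative ring laws, with arbitrary circuits in place of variables;
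\item the true equations $c=a+b$ and $c=a\cdot b$ between field elements;
\item $F=F'$, whenever $F$ and $F'$ unwind to the same formula.
\end{itemize}

Whenever we discuss $\PM d$, the field has characteristic $0$. An
\emph{identity} of $\Mat d$ is a non-commutative polynomial that vanishes on all
$d\times d$ matrices. A set $\cB$ of identities is a \emph{basis} if its
substitution instances generate all identities as a two-sided ideal. Fix a
finite basis $\cB$. The system $\PM d$ keeps the commutative law of
multiplication only for scalars, keeps the left and right forms of the other
laws, and has the axioms $R(H_1,\dots,H_m)=0$ for $R\in\cB$ and arbitrary
circuits $H_i$.

The \emph{generative complexity} $Q_{\cB}(f)$ is the least number of
substitution instances of members of $\cB$ that generate a two-sided ideal
containing $f$. If $F$ computes $f$, a $\PM d$-proof of $F=0$ has at least
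$Q_{\cB}(f)$ lines. Changing the finite basis changes $Q_{\cB}$ by at most a
constant factor \cite{LT13}.

\subsection{The main lower bound}

A \emph{bilinear circuit} for a matrix product $UV$ forms linear combinations of
the entries of $U$ and of the entries of $V$, multiplies them in pairs, and
outputs linear combinations of these products. Let $\omega$ be the exponent of
matrix multiplication over $\F$. For every $\varepsilon>0$ there are bilinear
circuits of size $O(n^{\omega+\varepsilon})$ \cite[Ch.~15]{BCS97}.

\begin{theorem}[Main lower bound]\label{thm:main}
Let $\F$ be any field, and let $A,B,C,Z$ be $n\times n$ matrices of distinct
variables. Every $\PC$-proof of
\begin{equation}\label{eq:assoc}
 \tr\bigl(((AB)C)Z\bigr)=\tr\bigl((A(BC))Z\bigr)
\end{equation}
has at least $n^4/16$ lines, whichever bilinear circuits compute the products.
Hence, for every $\varepsilon>0$, there is an explicit family of identities of
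degree $4$ and size $s$ that need $\Omega(s^{4/\omega-\varepsilon})$ lines.
The same bounds hold in $\PM d$ for every $d$, up to a constant factor.
\end{theorem}

\paragraph{Comments.}
(i) It was recently proved that $\omega\le9/4$, first over $\mathbb C$
\cite{OAI26} and then over every field \cite{Li26}. So the bound is
$\Omega(s^{16/9-\varepsilon})$. The schoolbook circuits already give
$\Omega(s^{4/3})$.

(ii) For the schoolbook circuits, $\Theta(n^4)$ is the true number of lines.

(iii) The lines may contain circuits of any size, depth and degree.

(iv) The same argument applies to $\tr((AB)(CZ))=\tr((BC)(ZA))$, whose two sides
are formulas of size $O(n^3)$.

\paragraph{Overview of the proof.}
We count applications of the \emph{associative} law of multiplication. All the
other axioms hold in the free commutative non-associative algebra. We map that
algebra linearly to matrices, so that all the consequences of one instance of
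associativity have rank at most $16$. The difference of the two sides of
\eqref{eq:assoc} goes to a permutation matrix of order $n^4$.

\subsection{Identities of $2\times2$ matrices}

Write $[u,v]=uv-vu$ and $u\circ v=uv+vu$. Put
\[
 U=\sum_{i=1}^n[x_{2i},y_{2i}],\qquad V=\sum_{j=1}^n[x_{3j},y_{3j}],\qquad
 f_n=\sum_{k=1}^n y_{1k}\,[x_{1k},\,U\circ V].
\]
This polynomial has a circuit of size $O(n)$. It is an identity of $\Mat2$,
since the anticommutator of two traceless $2\times2$ matrices is a scalar.

\begin{theorem}\label{thm:two}
For every finite basis $\cB$ of the identities of $\Mat2$ we have
$Q_{\cB}(f_n)=\Theta(n^3)$. So every $\PM2$-proof of $f_n=0$ has $\Omega(n^3)$
lines. A single summand of $f_n$ has a formula of size $O(n)$ and generative
complexity $\Theta(n^2)$.
\end{theorem}

Li and Tzameret made two conjectures. Conjecture~I asks, for some $d$, for
identities with $Q_{\cB}=\Omega(n^d)$ and circuits of size $O(n^r)$, where $r<d$.
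Conjecture~II says that a $\PC$-proof of the $d^2$ entry-wise equations of a
matrix identity $f$ needs $\Omega(Q_{\cB}(f))$ lines.

\begin{corollary}\label{cor:conj}
For $d=2$, Conjecture~I is true and Conjecture~II is false.
\end{corollary}

\subsection{The dependence on the number of variables}

For an identity $f$ of $\Mat d$, consider the least number of lines in a
$\PM d$-proof of $F=0$, over all circuits $F$ computing $f$. Let $\Lines_d(n,D)$
be the maximum of this number over all homogeneous identities of degree $D$ in
$n$ variables.

\begin{theorem}\label{thm:vars}
Let $d\ge2$ and $D\ge2d$. There is an integer $\ell_d(D)$, independent of the
finite basis, such that
\[
 \Lines_d(n,D)=\Theta\bigl(n^{D-\ell_d(D)}\bigr)\qquad(n\to\infty).
\]
\begin{enumerate}
\item[(a)] $\ell_d(2d+1)=1$. In this degree the maximum of $Q_{\cB}$ is also
$\Theta(n^{2d})$.
\item[(b)] With $p=\lfloor(2d+2)/3\rfloor$ and a constant $c_d$ depending only
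on $d$,
\[
 \frac{D}{\max(2,d-1)}-c_d\ \le\ \ell_d(D)\ \le\
 \Bigl\lceil\frac{D-2d}{p}\Bigr\rceil+1 .
\]
\end{enumerate}
\end{theorem}

Part (a) extends the theorem of Li and Tzameret to $d=2$ and shows that it is
optimal in its own degree. Part (b) gives larger lower bounds in higher degrees.
Its two sides agree up to an additive constant for $d\le5$. The exponent of $n$
is then $D/2+O(1)$ for $d=2,3$, it is $2D/3+O(1)$ for $d=4$, and it is
$3D/4+O(1)$ for $d=5$. The hard identities in Theorem~\ref{thm:vars} are not
explicit.

\paragraph{Overview of the proof.}
The number $\ell_d(D)$ is the largest $L$ such that the identities of degree $D$
are spanned by substitution instances with an argument of length at least $L$.
We bound it from above by counting trails in a path with loops. We bound it from
below by a Noetherian induction, which uses Kemer's theorems to gather the long
parts of an identity into a single argument.

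\section{Concluding remarks}

The bound that one would most like for $\PC$ is superpolynomial, and we do not
prove it. The exponent in Theorem~\ref{thm:main} reaches $2-\varepsilon$ for
every $\varepsilon$ only if $\omega=2$. We also obtain nothing for Extended
Frege, because our argument uses a grading that the Boolean axioms $x^2=x$
destroy. Finally, for $d\ge6$ the two slopes in Theorem~\ref{thm:vars}(b)
differ, by a factor smaller than $3/2$.

\section{Relation to previous work}

\paragraph{Relation to \cite{Hru11} and \cite{LT13}.}
The idea of making all axioms but one free, and counting generators of an ideal,
is Hrube\v s's. In both papers, making the hard identities explicit would
require explicit tensors of odd order whose rank exceeds what any flattening can
certify. In Theorems~\ref{thm:main} and~\ref{thm:two} the relevant tensors have
orders four and six, and a flattening is enough. The parameter count in
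Section~\ref{sec:count} is a variant of the counting arguments of these papers.

\paragraph{Relation to other previous works.}
Polynomial-size arithmetic proofs of matrix associativity appear in \cite{HT15}.
Circuits over non-associative algebras were studied by Hrube\v s, Wigderson and
Yehudayoff \cite{HWY10}, and our use of coefficient matrices follows Nisan
\cite{Nis91}. Liew \cite{Lie26} proves resolution lower bounds for the
associativity of integer multiplication, which is a different statement in a
different system. Lemma~\ref{lem:trail} adapts the classical staircase argument.
Section~\ref{sec:upper} follows the pattern of Kemer's work \cite{Kem91} and uses
the trace absorption of Razmyslov and Zubrilin.

\appendix
\section*{\Large Technical appendix}

\section{Formal preliminaries}

Let $\F\langle X\rangle$ be the free unital associative algebra on countably
many variables. A \emph{T-ideal} is a two-sided ideal closed under all
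substitutions, and $\Id(\cA)$ is the T-ideal of identities of an algebra $\cA$.
The standard polynomial is
$S_m=\sum_\sigma\sgn(\sigma)x_{\sigma(1)}\cdots x_{\sigma(m)}$. The Capelli
polynomial of rank $m$ is
$\sum_\sigma\sgn(\sigma)x_{\sigma(1)}y_1x_{\sigma(2)}\cdots y_{m-1}x_{\sigma(m)}$.
In characteristic $0$, every identity is a linear combination of multilinear
identities with some of their variables identified.

The proof of Theorem~\ref{thm:main} needs nothing further. The other two
theorems use the following results, all in characteristic $0$. See
\cite{GZ05,Row80} for expositions.

\begin{enumerate}
\item[(F1)] $\Mat d$ has no nonzero identity of degree below $2d$. Its
multilinear identities of degree $2d$ are exactly the scalar multiples of
$S_{2d}$ \cite{AL50}.
\item[(F2)] $S_4$ and $[[x,y]^2,z]$ form a basis of the identities of $\Mat2$
\cite{Dre81}.
\item[(F3)] T-ideals satisfy the ascending chain condition. Over an
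algebraically closed field, a T-ideal that contains a Capelli polynomial is the
ideal of identities of a finite-dimensional algebra \cite{Kem91}.
\item[(F4)] Let the T-ideal $\Gamma$ contain the Capelli polynomial of rank
$m+1$. Then every subspace of $\F\langle X\rangle/\Gamma$ that is closed under
linear substitutions is generated, under these substitutions, by its elements in
$x_1,\dots,x_m$ \cite{Reg79}.
\item[(F5)] (Shirshov.) Suppose that a finitely generated algebra over a
commutative ring $T$ satisfies a standard identity, and that all words in its
generators are integral over $T$. Then it is a finite $T$-module.
\item[(F6)] The algebra generated by the traces of words in finitely many
generic $k\times k$ matrices is finitely generated \cite{Pro76}. There is a
multilinear polynomial $\gamma_k$, alternating in $k^2$ of its variables, whose
values on $\Mat k$ are scalars and are not all zero \cite{Raz73,Row80}.
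\end{enumerate}
Left multiplication by $u$ on $\Mat k$ has trace $k\tr(u)$. So, summing over the
alternating variables $y_i$, we have on $\Mat k$
\begin{equation}\label{eq:absorb}
 \sum_{i=1}^{k^2}\gamma_k(\dots,uy_i,\dots)=k\tr(u)\,\gamma_k .
\end{equation}

\section{The lower bound for arithmetic proofs}

\subsection{The complexity measure}

Let $\cN$ be the free commutative non-associative unital algebra over $\F$. It
has a basis of \emph{monomials}: the element $1$, and the unordered binary trees
whose leaves are labelled by variables. The product of two trees joins them
under a new root. Every circuit $F$ computes an element $\widetilde F\in\cN$. An
\emph{associator} is an element $(f,g,h)=(fg)h-f(gh)$.

\begin{lemma}\label{lem:ideal}
Suppose that a $\PC$-proof of $F=G$ contains $k$ instances of the associative law
of multiplication. Then $\widetilde F-\widetilde G=\sigma_1+\dots+\sigma_k$,
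where each $\sigma_t$ lies in the ideal generated by a single associator.
\end{lemma}

\begin{proof}
The $k$ instances give $k$ associators. Every other axiom holds in $\cN$. This
includes the circuit axiom, since $\widetilde F$ depends only on the formula to
which $F$ unwinds. The rules preserve congruence modulo any ideal. So every line
holds modulo the ideal generated by the $k$ associators.
\end{proof}

A monomial of degree four in four distinct variables has the shape $(pq)(rs)$ or
$((pq)r)s$. In both cases call $\{p,q\}\,|\,\{r,s\}$ its \emph{split}. Whenever a
product of two variables is a subterm of the monomial, these two variables form
one half of the split.

For $f\in\cN$ define an $n^4\times n^4$ matrix $\Lambda(f)$. Its rows are the
pairs $(a,c)$ of an entry of $A$ and an entry of $C$. Its columns are the pairs
$(b,z)$ of an entry of $B$ and an entry of $Z$. The entry in row $(a,c)$ and
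column $(b,z)$ is the sum of the coefficients in $f$ of the monomials with split
$\{a,b\}\,|\,\{c,z\}$, namely
\[
 (ab)(cz),\quad((ab)c)z,\quad((ab)z)c,\quad((cz)a)b,\quad((cz)b)a .
\]
The map $\Lambda$ is linear.

\begin{lemma}\label{lem:rank}
If $\sigma$ lies in the ideal generated by one associator $(f,g,h)$, then
$\Lambda(\sigma)$ has rank at most $16$.
\end{lemma}

\begin{proof}
The element $\sigma$ is a linear combination of products
$u_t(\cdots(u_1(f,g,h))\cdots)$ with $t\ge0$. Expand $f,g,h$ and all the $u_i$
into monomials. An associator vanishes if one of its arguments is $1$. So the
terms of degree four are of two kinds.

A term of the first kind is a scalar times an associator of three monomials, two
of which are variables while the third is a product $pq$. Both trees of this
associator contain the subterm $pq$. If the four variables are distinct, the two
trees have the same split and their contributions to $\Lambda$ cancel. If not,
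neither tree contributes.

A term of the second kind is a scalar times a variable times an associator of
three variables. These terms add up to $u\cdot(f_1,g_1,h_1)$, where
$f_1,g_1,h_1$ are the linear parts of $f,g,h$ and $u$ is a linear form. Therefore
\[
 \Lambda(\sigma)=\Lambda\bigl(((f_1g_1)h_1)u\bigr)
               -\Lambda\bigl(((g_1h_1)f_1)u\bigr).
\]
Consider either of the two products. Assign the matrices $A,B,C,Z$ bijectively to
its four linear forms, and keep in each form only the variables of its matrix.
Eight assignments give the required split. Each of them contributes a matrix
with entries $\alpha(a)\gamma(c)\cdot\beta(b)\zeta(z)$, where
$\alpha,\beta,\gamma,\zeta$ are the coefficient vectors of the forms. Such a
matrix has rank at most one.
\end{proof}

\subsection{Concluding the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The correctness of a bilinear circuit depends only on the bilinearity of
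multiplication, so the circuit computes the matrix product over $\cN$ as well.
Thus the two sides of \eqref{eq:assoc} compute
\[
 \widetilde F=\sum_{i,j,k,l}((a_{ij}b_{jk})c_{kl})z_{li},\qquad
 \widetilde G=\sum_{i,j,k,l}(a_{ij}(b_{jk}c_{kl}))z_{li}.
\]
In every monomial of $\widetilde G$ the split pairs $b$ with $c$, so
$\Lambda(\widetilde G)=0$. In row $(a_{ij},c_{kl})$, the matrix
$\Lambda(\widetilde F)$ has a single nonzero entry, a $1$ in column
$(b_{jk},z_{li})$. So it is a permutation matrix of order $n^4$. By
Lemmas~\ref{lem:ideal} and~\ref{lem:rank}, a proof contains at least $n^4/16$
instances of associativity.

The equation \eqref{eq:assoc} can be written with size
$O(n^{\omega+\delta})$ for any $\delta>0$, which gives the second assertion.

For the third, note that \eqref{eq:assoc} holds in the free associative algebra,
so it is provable in every $\PM d$. Each member of $\cB$ vanishes as a
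commutative polynomial, and so has a fixed $\PC$-proof. By substituting circuits
into these proofs, we turn a $\PM d$-proof into a $\PC$-proof with at most a
constant times as many lines.
\end{proof}

For Comment (ii), fix $i$ and $l$. Distributing, reassociating $n^2$ products and
interchanging a double sum proves $((AB)C)_{il}=(A(BC))_{il}$ in $O(n^2)$ lines.
For Comment (iv), the two sides there have the same images under $\Lambda$ as
$\widetilde F$ and $\widetilde G$.

\section{The algebra of $2\times2$ matrices}

Let $H=[x_1,[x_2,x_3]\circ[x_4,x_5]]$. This is an identity of $\Mat2$, and
$[[x,y]^2,z]$ is a scalar multiple of one of its instances. By (F2), we may take
$\cB=\{S_4,H\}$. Both polynomials vanish when one of their arguments is $1$.

For a polynomial $g$ in two variables $x,y$, let $\varphi(g)$ be the sum of the
coefficients of the words
\[
 yxxyxy\qquad\text{and}\qquad xyxyyx .
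\]
Put $K=[x,y]$, so that $K^2=xyxy-xyyx-yxxy+yxyx$. Then
\begin{equation}\label{eq:nonzero}
 \varphi(y[x,K^2])=1 .
\end{equation}
Consider an expression $\alpha R(w_1,\dots,w_m)\beta$, where $R\in\cB$ and
$\alpha,\beta,w_i$ are words in $x,y$. Its \emph{pieces} are the words
$w_1,\dots,w_m$ and $\alpha\beta$. A piece is \emph{mixed} if it contains both
letters.

\begin{lemma}\label{lem:mixed}
$\varphi$ vanishes on every such expression that has a mixed piece.
\end{lemma}

\begin{proof}
We may assume that the expression has degree three in each letter and that no
$w_i$ is empty.

Let $R=S_4$. The four arguments must be distinct, so they are $x$, $y$ and two
words of length two, and $\alpha\beta$ is empty. As some piece is mixed, the
expression is $\pm S_4(x,y,xy,yx)$. In $S_4(x,y,xy,yx)$, the word $yxxyxy$ arises
as $yx|xy|x|y$ and as $yx|x|y|xy$, both with sign $-1$. The word $xyxyyx$ arises
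as $x|y|xy|yx$ and as $xy|x|y|yx$, both with sign $+1$. The total is zero.

Let $R=H$. The mixed piece must be an argument $w\in\{xy,yx\}$, and the other
four arguments are $x,x,y,y$. Up to a scalar, the expression is one of
\[
 [w,K^2],\qquad [x,[w,y]\circ K],\qquad [y,[w,x]\circ K].
\]
For the first, $\varphi(xyK^2)=\varphi(K^2xy)=-1$ and
$\varphi(yxK^2)=\varphi(K^2yx)=1$. For the second, $\varphi([x,W])$ is the
coefficient of $yxyyx$ in $W$ minus the coefficient of $xyxyy$. This is zero for
both of
\begin{align*}
 [xy,y]\circ K&=xyxyy-xyyyx-yxxyy+yxyyx,\\
 [yx,y]\circ K&=xyyxy-xyyyx-yyxxy+yyxyx .
\end{align*}
Finally, the anti-automorphism that exchanges $x$ and $y$ preserves $\varphi$ and
$K$. Up to sign, it turns the third form into the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For a polynomial $f$, define a matrix $\Lambda(f)$ with rows and columns indexed
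by $[n]^3$. To get the entry in row $(k,i,j)$ and column $(k',i',j')$, take the
part of $f$ that is multilinear in
\[
 x_{1k},\ x_{2i},\ x_{3j},\ y_{1k'},\ y_{2i'},\ y_{3j'},
\]
erase the subscripts, and apply $\varphi$. By \eqref{eq:nonzero}, $\Lambda(f_n)$
is twice the identity matrix of order $n^3$. A single summand of $f_n$ gives rank
$n^2$.

Let $\sigma=\sum_t\alpha_tR(h_1,\dots,h_m)\beta_t$ lie in the ideal of one
substitution instance. Expand it into words. Sort the contributions to
$\Lambda(\sigma)$ according to which of the places
$\alpha,h_1,\dots,h_m,\beta$ supplies each of the six variables. There are at
most $7^6$ distributions.

A distribution with a mixed piece contributes zero, by Lemma~\ref{lem:mixed}. In
any other distribution, erasing subscripts turns each piece into a power of one
letter, so the value of $\varphi$ depends only on the distribution. The entry
contributed is this value times one factor for each piece, namely the sum of the
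coefficients of the words that the piece can be. Each factor depends only on the
row or only on the column. So the distribution contributes rank at most one.

Hence $\Lambda(\sigma)$ has rank at most $7^6$, and $Q_{\cB}(f_n)\ge n^3/7^6$. In
the same way a single summand needs $n^2/7^6$ instances. Expanding $U$ and $V$
gives the matching upper bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
Conjecture~I holds with $r=1$, by Theorem~\ref{thm:two}. For Conjecture~II, we
prove the entry-wise equations of $f_n=0$ in $\PC$. Each commutator has trace
zero by a proof with $O(1)$ lines, so $\tr U=\tr V=0$ takes $O(n)$ lines. Then
$O(1)$ lines show that $U\circ V$ is a scalar matrix, and $O(1)$ lines for each
$k$ show that the $k$th summand vanishes. The total is $O(n)$, whereas
$Q_{\cB}(f_n)=\Omega(n^3)$.
\end{proof}

\section{Bounds in terms of the number of variables}

Let $I=\Id(\Mat d)$. Let $M_L$ be the span of the polynomials
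$G(w_1,\dots,w_m)$, where $G\in I$ is multilinear, the $w_i$ are words, and some
$w_i$ has length at least $L$. This is a multigraded two-sided ideal, closed
under linear substitutions. By linearization, it has the following property.

\begin{quote}
($*$) Suppose that $G\in I$ is linear in one of its variables. Substitute for
that variable a combination of words of length at least $L$, and for the other
variables arbitrary polynomials. The result lies in $M_L$.
\end{quote}
In particular $wg,gw\in M_L$ whenever $g\in I$ and $w$ is a word of length at
least $L$.

Define $\ell_d(D)$ as the largest integer $L$ such that $M_L$ contains all
homogeneous identities of degree $D$. It is enough to require this of the
multilinear ones. For an integer $L$ with $1\le L\le D$, the part of $M_L$ of
degree $D$ is spanned by the polynomials
\begin{equation}\label{eq:long}
 G(w,x_{i_1},\dots,x_{i_{D-L}}),\qquad
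 G\in I\text{ multilinear},\quad |w|=L .
\end{equation}
To see this, treat one factor of length $L$ of the long argument as a variable,
and every other letter as a separate variable.

\subsection{The counting argument}\label{sec:count}

\begin{proposition}\label{prop:count}
$\Lines_d(n,D)=\Theta(n^{D-L})$, where $L=\ell_d(D)$.
\end{proposition}

\begin{proof}
For the upper bound, write $f$ as a combination of the polynomials
\eqref{eq:long}, with $G$ taken from a fixed linear basis of the multilinear
identities of degree $D-L+1$. Collect the terms with the same $G$ and the same
$i_1,\dots,i_{D-L}$. This writes $f$ as a sum of $O(n^{D-L})$ substitution
instances of finitely many identities. Each instance has a proof with $O(1)$
lines, and we add these equations.

For the lower bound, choose a multilinear identity $g(x_1,\dots,x_D)$ outside
$M_{L+1}$. Choose a functional $\varphi$ on the multilinear polynomials in
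$x_1,\dots,x_D$ that vanishes on those in $M_{L+1}$ and has $\varphi(g)=1$. Put
$N=\lfloor n/D\rfloor$ and use variables $x_{ji}$ with $j\in[D]$ and $i\in[N]$.
For a polynomial $f$, let $\Lambda(f)\in\F^{N^D}$ have as its
$(i_1,\dots,i_D)$ coordinate the value of $\varphi$ on the part of $f$ that is
multilinear in $x_{1i_1},\dots,x_{Di_D}$. Then $\Lambda$ vanishes on $M_{L+1}$,
and
\[
 f_c=\sum c_{i_1\dots i_D}\,g(x_{1i_1},\dots,x_{Di_D})
 \qquad\text{satisfies}\qquad\Lambda(f_c)=c .
\]

Take a proof of $f_c=0$ with $k$ lines, and set all other variables to zero. Let
$\delta_t\in I$ be the difference of the polynomials computed by the two sides of
line $t$. Each $\delta_t$ has one of the forms
\[
 0,\qquad R(h_1,\dots,h_m)\ \ (R\in\cB),\qquad-\delta_i,\qquad
 \delta_i+\delta_j,\qquad\delta_iu+v\delta_j\qquad(i,j<t).
\]
Delete all terms of degree above $L$ from all the polynomials $h_i,u,v$, and
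recompute the sequence. By induction on $t$, each $\delta_t$ changes by an
element of $M_{L+1}$. So $c$ is a polynomial function of the $O(kn^L)$ remaining
coefficients.

For a given $k$ only finitely many polynomial maps arise, one for each choice of
the forms, the indices and the members of $\cB$. If the number of coefficients is
less than $N^D$, the image of each map lies in a hypersurface. As $\F$ is
infinite, some $c$ lies outside all these hypersurfaces. For this $c$, every
proof has $\Omega(n^{D-L})$ lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vars}(a)]
Let $D=2d+1$, and let $\varphi$ send each multilinear word to its sign as a
permutation. By (F1) and \eqref{eq:long}, the multilinear part of $M_2$ is spanned
by the polynomials $S_{2d}(x_ix_j,\dots)$. Fix the order of the $2d-1$ single
letters. The block $x_ix_j$ has $2d$ possible positions. They give words of the
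same sign, with alternating coefficients. So $\varphi$ vanishes on $M_2$. But
$\varphi(x_1S_{2d}(x_2,\dots,x_{2d+1}))=(2d)!\ne0$. Hence $\ell_d(2d+1)=1$.

It follows that $Q_{\cB}=O(n^{2d})$ in this degree. Conversely, suppose that
$f_c$ is a sum of $k$ expressions $\sum_t\alpha_tR(h_1,\dots,h_m)\beta_t$. By
(F1), the terms of $\sum_t\alpha_t\otimes\beta_t$ of total degree at least two
contribute nothing in degree $2d+1$. So $\Lambda(f_c)$ depends only on the terms
of degree at most one of this tensor and of the $h_i$. These are $O(kn)$
coefficients, and the same count gives $k=\Omega(n^{2d})$ for some $c$.
\end{proof}

\subsection{The lower bound}

Consider a directed path $0\to1\to\dots\to a$, with loops attached to some of its
vertices. Regard all arrows and loops as distinct variables. The \emph{weight} of
the path is $a$ plus the number of vertices that have loops. Its \emph{trail
functional} sends a multilinear word to $1$ if the word is a trail from $0$ to
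$a$ through all arrows and loops, and to $0$ otherwise.

\begin{lemma}\label{lem:trail}
If the weight is at most $2d-1$, the trail functional vanishes on all multilinear
identities of $\Mat d$.
\end{lemma}

\begin{proof}
Let $b$ vertices have loops. List the other $a+1-b$ vertices in order, and
identify the first with the second, the third with the fourth, and so on. The new
graph has $\lceil(a+b+1)/2\rceil\le d$ vertices.

The identified pairs span disjoint intervals of the path. Each such interval
becomes a cycle, and the arrows outside these intervals are bridges. A complete
trail must finish each cycle before it crosses the next bridge. So the complete
trails from $0$ to $a$ are the same as before.

Substitute the matrix unit $E_{uv}$ for each edge $u\to v$ of the new graph. The
trail functional is then the entry, in the row of $0$ and the column of $a$, of
the value of the polynomial.
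\end{proof}

\begin{proposition}\label{prop:lower}
$\ell_d(D)\le h$, where $h=\lceil(D-2d)/p\rceil+1$.
\end{proposition}

\begin{proof}
Take a path with $a=2d-p$ arrows. Since $3p\le2d+2$, it contains the vertices
$0,2,\dots,2p-2$. Distribute $D-a$ loops as evenly as possible among these $p$
vertices. Each gets at least one loop and at most $h$. The weight is $2d$. Let
$\varphi$ be the trail functional.

Substitute into $S_{2d}$ the $a$ arrows and, for each of the $p$ vertices, the
product of its loops. Exactly one ordering of the arguments is a trail. So
$\varphi$ takes the value $\pm1$ on this identity.

It remains to show that $\varphi$ vanishes on every multilinear polynomial
\eqref{eq:long} with $|w|=h+1$. This is clear unless $w$ is a factor of a complete
trail. In that case $w$ contains an arrow. Contract $w$ to a single arrow. The
value of $\varphi$ on $G(w,\dots)$ is the value on $G$ of the trail functional of
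the contracted path.

If $w$ contains two arrows, the contracted path has fewer arrows. If $w$ contains
just one, its $h$ loops all lie at the same end of that arrow, because the
vertices with loops are not adjacent. That vertex then loses all its loops. In
both cases the weight drops below $2d$, and Lemma~\ref{lem:trail} applies.
\end{proof}

\subsection{The upper bound}\label{sec:upper}

Put $\mu=\max(2,d-1)$. Call a T-ideal $\Gamma\subseteq I$ \emph{good} if, for
some constant $c$ and all $D$, its homogeneous elements of degree $D$ lie in
$M_{D/\mu-c}$. Together with Propositions~\ref{prop:count} and~\ref{prop:lower},
the following completes the proof of Theorem~\ref{thm:vars}.

\begin{proposition}
$I$ is good.
\end{proposition}

\begin{proof}
The spaces $I$ and $M_L$ are defined over $\mathbb Q$, so we may assume that $\F$
is algebraically closed.

The T-ideal $I^2$ is good, because one factor of a product has at least half of
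its degree. By (F3) there is a maximal good T-ideal $\Gamma$ with
$I^2\subseteq\Gamma\subseteq I$. Suppose that $\Gamma\ne I$. We shall construct a
larger good T-ideal.

The ideal $I$ contains the Capelli polynomial of rank $d^2+1$. Hence $\Gamma$
contains the one of rank $m+1$, where $m=2d^2+1$. By (F3), $\Gamma=\Id(\cA_0)$
for a finite-dimensional algebra $\cA_0$. We may adjoin a unit to $\cA_0$, since
$\Gamma$ is closed under adding scalars to variables.

\paragraph{Step 1: truncating the radical.}
Write $\cA_0=S\oplus J_0$, where $S$ is a semisimple subalgebra and $J_0$ is the
radical. For a multilinear $g\notin\Gamma$, let $\nu(g)$ be the least number of
arguments from $J_0$ in a nonzero evaluation of $g$ on elements of $S\cup J_0$.
As $J_0$ is nilpotent, $\nu(g)$ has a maximum $\nu$ over the multilinear
$g\in I\setminus\Gamma$. Put
\[
 J=\eta J_0\oplus\dots\oplus\eta^\nu J_0,\qquad
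 \cA=S\oplus J\ \subseteq\ \cA_0[\eta]/(\eta^{\nu+1}).
\]
Then $J$ is the radical of $\cA$, we have $J^{\nu+1}=0$, and
$I\cap\Id(\cA)=\Gamma$.

Let $\cG$ consist of the multilinear $g\in I$ that vanish on all evaluations in
$S\cup J_0$ with fewer than $\nu$ arguments from $J_0$. It contains a
non-identity of $\cA$. It is closed under replacing a variable by a product of new
variables, and under multiplication by new variables. Counting powers of $\eta$
shows that, on $\cA$,
\begin{equation}\label{eq:K}
 \text{each $g\in\cG$ vanishes if an argument lies in $J^2$, and $J$ annihilates
 its values.}
\end{equation}

\paragraph{Step 2: an extremal labelling.}
A \emph{frame} is a decomposition $1=\sum e_v$ into primitive orthogonal
idempotents of $\cA$. We call its indices \emph{vertices}. The simple factors of
$\cA/J$ are \emph{blocks}. A block isomorphic to $\Mat k$ has \emph{size} $k$, and
it receives $k$ vertices of each frame. If $v,w$ lie in different blocks, then
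$e_v\cA e_w\subseteq J$. If they lie in the same block, then $e_v$ is the product
of an element of $e_v\cA e_w$ and an element of $e_w\cA e_v$.

Each variable of a multilinear polynomial has a left end and a right end. A
\emph{labelling} assigns a vertex to every end. It is \emph{live} if the
polynomial has a nonzero value in which every variable with labels $(v,w)$ lies
in $e_v\cA e_w$. Its \emph{size} is the total size of the blocks that it meets.

Among all $g\in\cG$, all frames and all live labellings, choose one of maximum
size $r$. Subject to this, let it meet as few blocks as possible. Call these
blocks $b_1,\dots,b_q$, and their sizes $d_1,\dots,d_q$. For any block $b$, let
$\epsilon_b=\sum_{v\in b}e_v$ in the chosen frame.

We modify $g$ twice, keeping the labelling live. First, fix a label $v$ in each
$b_i$. For every other vertex $w$ of $b_i$, insert next to an end labelled $v$ a
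\emph{detour}: a product of two new variables, labelled $(v,w)$ and $(w,v)$. We
still call the result $g$. Now all $r$ vertices occur as labels.

Second, call a variable \emph{crossing} if its two labels lie in different
blocks. The crossing variables form a connected graph on $[q]$, since some
monomial of $g$ is nonzero in the live evaluation. If $q\ge2$, replace each
crossing variable $x$, with labels $(v,w)$, by $zxz'$. Here $z,z'$ are new
variables called \emph{ports}, labelled $(v,v)$ and $(w,w)$. If $q=1$, multiply
$g$ on the left by a single port, labelled $(v,v)$ for a $v$ such that $e_v$ does
not annihilate the live value. Call the result $g'$ and its labelling $\lambda$.
Each port $z_j$ belongs to a block $b_{i(j)}$, and each $b_i$ has a port.

\begin{claim}
Let $\lambda'$ be a live labelling of $g'$, in any frame, that separates every two
ends separated by $\lambda$. Then $\lambda'=\pi\lambda$ for an injection $\pi$ of
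vertices that maps each $b_i$ onto a block.
\end{claim}

Indeed, $\lambda'$ has at least $r$ labels, and its size is at most $r$. So it has
exactly $r$ labels, these fill whole blocks, and $\lambda'=\pi\lambda$. If $\pi$
sent the two vertices of a detour to different blocks, both variables of the
detour would lie in $J$, contrary to \eqref{eq:K}. So $\pi$ maps each $b_i$ into
a block. By the minimality of $q$, these blocks are distinct. This proves the
claim.

\paragraph{Step 3: making the ports act as scalars.}
Let $\xi$ be a new variable. For an end $e$, let $t_e$ be the operator that
inserts $\xi$ at that end. These operators commute. With two more variables
$y,y'$, put
\[
 P=\prod_{\lambda(e)\ne\lambda(e')}(t_e-t_{e'})^{2\nu+1},\qquad
 G=y\,(Pg')\,y'\ \in\ I ,
\]
where the product is over unordered pairs of ends. Write $G=G(a;z)$, where $z$
lists the ports and $a$ lists all other variables.

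Let $\beta$ range over the injections from $[q]$ to the set of blocks such that
$\beta(i)$ has size $d_i$. Let $\Omega_\beta(a)$ be the value of $G$ with
$z_j=\epsilon_{\beta(i(j))}$ for all $j$. Suppose that each $z_j\in\cA$ is a
scalar $z_j^{(b)}$ on every block $b$ of size $d_{i(j)}$. We claim that
\begin{equation}\label{eq:scalar}
 G(a;z)=\sum_\beta\Bigl(\prod_jz_j^{(\beta(i(j)))}\Bigr)\Omega_\beta(a).
\end{equation}

By Zariski density we may assume that the eigenvalues of $\xi$ in all the blocks
are distinct. Its spectral idempotents then form a frame. Expand $Pg'$ over the
labellings in this frame. If two ends have the same label, $t_e-t_{e'}$ acts as a
difference of two commuting operators whose $(\nu+1)$st powers vanish. So $P$
kills every labelling that identifies two ends separated by $\lambda$. Only the
labellings $\pi\lambda$ of the Claim remain.

In such a labelling, every crossing variable lies in $J$. By \eqref{eq:K}, a port
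therefore matters only modulo $J$. This holds for $q=1$ too, by the second half of
\eqref{eq:K}. Modulo $J$, the element $e_vz_je_v$ is $e_v$ times the scalar of
$z_j$ on the block of $v$. Grouping the labellings by the map $\beta$ that $\pi$
induces on blocks gives \eqref{eq:scalar}.

Let $Z_k$ be the span of the substitution instances of $\gamma_k$. A
\emph{placement} selects one port of each $b_i$. For $u_i\in Z_{d_i}$, let
$G[a;u]$ be obtained by putting $u_i$ at the selected port of $b_i$, and $1$ at
all other ports. By \eqref{eq:scalar}, its class modulo
$I\cap\Id(\cA)=\Gamma$ does not depend on the placement. Define
\[
 \Gamma'=\Gamma+\operatorname{span}\{G[a;u]:
 a\text{ a tuple of polynomials},\ u_i\in Z_{d_i}\}.
\]
This is a T-ideal contained in $I$.

It is larger than $\Gamma$. To see this, take the chosen live evaluation of $g$,
put $y=y'=1$, and let $\xi$ be a combination of the chosen frame with distinct
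coefficients. Evaluate $u_i$ so that it is $1$ on $b_i$ and $0$ on the other
blocks. By \eqref{eq:scalar} the value of $G[a;u]$ is $\Omega_\beta(a)$ with
$\beta(i)=b_i$. This is nonzero, because $P$ acts on the labelling $\lambda$ as a
nonzero scalar.

\paragraph{Step 4: finitely many tuples $a$ suffice.}
Consider only polynomials in $x_1,\dots,x_m$, and evaluate them at $m$ generic
elements of $\cA$. In the blocks, these elements become independent tuples of
generic matrices. Let $T_k$ be the algebra generated by the traces of words in $m$
generic $k\times k$ matrices, and let $T=T_{d_1}\otimes\dots\otimes T_{d_q}$. By
(F6), $T$ is Noetherian. Each $\beta$ identifies $T$ with the algebra $T_\beta$
generated by the traces in the blocks $\beta(1),\dots,\beta(q)$.

Let $\cA_\beta$ be the quotient of $\cA$ by the ideal generated by the $e_v$ that
lie outside these $q$ blocks. Linearize $G$ in $\xi$. The result lies in $\cG$.
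With the ports set to $\epsilon_{\beta(i(j))}$, it vanishes whenever another
argument lies in that ideal. Otherwise, splitting this argument into two factors
would give a live labelling of size greater than $r$. So $\Omega_\beta$ comes from
a multilinear map on $\cA_\beta$, by repeating the argument $\xi$.

Every word in the generic elements of $\cA_\beta$ is integral over $T_\beta$: it
is a root of the $(\nu+1)$st power of the product of its characteristic
polynomials in the $q$ blocks. By (F5), the $T_\beta$-algebra generated by these
elements is a finite $T_\beta$-module. Hence all the values $\Omega_\beta(a)$ lie
in one finite $T_\beta$-module. As $T$ is Noetherian, the $T$-module generated by
the vectors $(\Omega_\beta(a))_\beta$ is generated by those of finitely many
tuples $a^{(1)},\dots,a^{(N)}$.

By \eqref{eq:absorb}, the scalar values of $Z_k$ form an ideal of $T_k$. So the
products $u_1\otimes\dots\otimes u_q$ span an ideal of $T$. Now \eqref{eq:scalar}
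shows that, modulo $\Gamma$, every $G[a;u]$ in $m$ variables is a linear
combination of polynomials $G[a^{(k)};u']$. We may take all the $u'_i$
homogeneous. Such a polynomial has degree at most $\sum_i\deg u'_i+O(1)$.

The spaces $\Gamma$ and $M_L$ are graded and closed under linear substitutions.
So by (F4), $\Gamma'$ is good provided that the following holds:
\begin{quote}
if the $u_i$ are homogeneous and $E=\sum_i\deg u_i$, then $G[a;u]\in M_{E/\mu}$
for some placement.
\end{quote}

\paragraph{Step 5: finding a long argument.}
If $q=1$, apply ($*$) to $G$ and its port.

Let $2\le q\le d$. The graph of crossing variables has a spanning tree with
$q-1\le\mu$ edges. So some crossing variable joins blocks $b_i,b_{i'}$ with
$\deg u_i+\deg u_{i'}\ge E/\mu$. Select its two ports. Then $G[a;u]$ is a
combination of instances of $ygy'$, in each of which one argument contains both
$u_i$ and $u_{i'}$ as factors. Apply ($*$).

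Let $q\ge d+1$, and take any placement. We treat each monomial $w$ of $g'$
separately. Number the selected ports $1,\dots,q$ in the order in which they occur
in $w$, and put $k=q-d+1\ge2$. The set $[q]$ is covered by
\[
 \lceil q/k\rceil\ \le\ 1+\lceil(d-1)/2\rceil\ \le\ \mu
\]
intervals of length $k$. So, for some $i$, the ports $i,\dots,i+k-1$ carry total
degree at least $E/\mu$.

Take the left ends of the ports $1,\dots,i$ and the right ends of the ports
$i+k-1,\dots,q$. These are $d+1$ ends with distinct labels. So $P$ is divisible by
the Vandermonde determinant of their operators. Hence $Pw$ is a linear combination
of polynomials
\[
 h_0\Bigl(\sum_\sigma\sgn(\sigma)\,
 \xi^{\sigma(0)}h_1\xi^{\sigma(1)}\cdots h_d\,\xi^{\sigma(d)}\Bigr)h_{d+1},
\]
where $\sigma$ ranges over the permutations of $\{0,\dots,d\}$, and the word $h_i$
contains all the ports $i,\dots,i+k-1$. The sum in parentheses is an identity of
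$\Mat d$, because $1,\xi,\dots,\xi^d$ are linearly dependent there. It is linear
in $h_i$, so ($*$) applies again.

Thus $\Gamma'$ is good, contrary to the maximality of $\Gamma$.
\end{proof}

\end{document}
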